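\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CA}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\bx}{\bar x}
\newcommand{\by}{\bar y}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\HQ}{HQ}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

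\begin{document}

\title{The Hofer--Zehnder conjecture beyond semi-simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hofer--Zehnder conjecture for strongly non-degenerate Hamiltonian diffeomorphisms of closed monotone symplectic $2n$-manifolds whose minimal Chern number exceeds $n/2$ and whose first Chern class is not invertible in quantum cohomology. No semi-simplicity is required, and the last condition can often be read off the Betti numbers. We also show that such a map with finitely many periodic points has an elliptic fixed point and is recurrent in the spectral norm. The proof rests on a factorization of the quantum Steenrod operation of a socle class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
In this paper we establish the non-degenerate Hofer--Zehnder conjecture for a class of monotone symplectic manifolds whose quantum cohomology need not be semi-simple.

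The conjecture, \cite[p.~263]{HZ}, predicts that a Hamiltonian diffeomorphism with more fixed points than Arnold's lower bound has infinitely many periodic points. For $S^2$ this is Franks' theorem, \cite{Fr}. In higher dimensions the main result is due to Shelukhin, \cite{Sh:HZ}, who proved it, with fixed points counted homologically, for monotone manifolds with semi-simple even quantum cohomology. \c Cineli, Ginzburg and G\"urel found a short proof in the non-degenerate case, \cite{CGG:HZ}, and their paper is our starting point. Shelukhin's theorem has since been extended to semi-positive manifolds with semi-simple quantum cohomology, \cite{AL}, to weighted projective spaces, \cite{Al}, and to toric manifolds, where semi-simplicity holds after a bulk deformation, \cite{BX}. The conjecture also holds, trivially, whenever the Conley conjecture does; see \cite{GG:Rev}. Further criteria for the existence of infinitely many periodic points are proved in \cite{BSWX}.

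The proofs in \cite{Sh:HZ,CGG:HZ} have two halves. If a map has finitely many periodic points and a non-zero Floer differential, then the finite bars in its barcode grow under iteration. Semi-simplicity, on the other hand, bounds the lengths of these bars for all maps at once. The first half works on every monotone manifold. The second is the obstacle, for no such bound is available in general.

We use no \emph{a priori} bound on the barcode. Instead, we let the bars grow and study what is left of Floer theory at bounded energy. This turns out to be a commutative algebra. With the help of quantum Steenrod operations we find in it a fixed point whose iterates behave like the minimum of the Hamiltonian of a circle action. Such a point is incompatible with long bars.

\subsection{Main theorem}
Let $(M^{2n},\omega)$ be a closed connected symplectic manifold. We assume throughout that $M$ is \emph{monotone}: $[\omega]$ is a positive multiple of $c_1=c_1(TM)$ in $\Ho^2(M;\R)$, and $\langle c_1,\pi_2(M)\rangle=N\Z$ with $N\geq 1$. For a Hamiltonian diffeomorphism $\varphi$, let $\PP_k(\varphi)$ be the set of its $k$-periodic points with contractible orbits. Only such periodic points are considered below. We call $\varphi$ \emph{strongly non-degenerate} if all its iterates are non-degenerate, and \emph{perfect} if $\PP_k(\varphi)=\PP_1(\varphi)$ for all $k\geq1$. We write $\mu$ and $\hat\mu$ for the Conley--Zehnder index and the mean index, $\gamma$ for the spectral norm, and $\HQ(M;\F)$ for the small quantum cohomology.

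\begin{Theorem}\label{thm:HZ}
Assume that $N>n/2$ and that $c_1$ is not invertible in $\HQ(M;\Q)$. Let $\varphi$ be a strongly non-degenerate Hamiltonian diffeomorphism of $M$ with finitely many periodic points. Then
\begin{itemize}
\item[(i)] $\varphi$ is perfect and $|\PP_1(\varphi)|=\dim \Ho^*(M;\F)$ for every field $\F$, i.e., $\varphi$ is a pseudo-rotation;
\item[(ii)] $\varphi$ has an elliptic fixed point $x$ with $\sup_{k\geq1}\big(\hat\mu(x^k)-\mu(x^k)\big)=n$;
\item[(iii)] $\liminf_{k\to\infty}\gamma(\varphi^k)=0$ over $\F_p$, for every sufficiently large prime $p$.
\end{itemize}
\end{Theorem}

Set $B_j=\sum_{i\in\Z} \dim\Ho^{j+2Ni}(M;\Q)$.

\begin{Corollary}\label{cor:HZ}
Assume that $N>n/2$ and that one of the following conditions holds:
\begin{itemize}
\item[(a)] $B_j\neq B_{j+2}$ for some $j$, as is the case when $N$ does not divide the Euler characteristic of $M$;
\item[(b)] the localization $\HQ^{\mathrm{even}}(M;\Q)[c_1^{-1}]$ is semi-simple or zero.
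\end{itemize}
Then every strongly non-degenerate $\varphi$ with $|\PP_1(\varphi)|>\dim\Ho^*(M;\Q)$ has infinitely many periodic points.
\end{Corollary}

Indeed, if $c_1$ is not invertible, Theorem \ref{thm:HZ} applies. If it is invertible, then (a) fails, and (b) is the hypothesis of \cite[Thm.~A]{Sh:HZ}. We also obtain cases of the non-degenerate Conley conjecture.

\begin{Corollary}\label{cor:Conley}
Let $M$ be as in Theorem \ref{thm:HZ}. If $\Ho^*(M;\Z)$ has torsion or $\pi_1(M)$ has a proper subgroup of finite index, then every strongly non-degenerate Hamiltonian diffeomorphism of $M$ has infinitely many periodic points.
\end{Corollary}

Theorem \ref{thm:HZ} and Corollary \ref{cor:Conley} are derived in Section \ref{sec:implications} from an index estimate, Theorem \ref{thm:main}.

Let us comment on the hypotheses. Condition (a) is purely topological. Condition (b) says that, for $N>n/2$, semi-simplicity is needed only away from the zero eigenvalue of quantum multiplication by $c_1$. In the standard examples this eigenvalue is exactly where it fails.

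\begin{Example}
Let $M$ be a non-linear smooth complete intersection in a projective space, with $n\geq3$ and $N>n/2$. By \cite{Be}, the quantum powers $1,h,\ldots,h^n$ of the hyperplane class are independent, and $h^{n+1}$ is a multiple of $qh^{n+1-N}$. Thus $c_1=Nh$ is a zero divisor and Theorem \ref{thm:HZ} applies, while $\HQ^{\mathrm{even}}(M;\Q)$ has nilpotents unless $M$ is a quadric.

Condition (a) holds whenever $N\geq2$ and the odd cohomology is non-zero and concentrated in one degree. This covers the smooth complete intersections in rational homogeneous varieties with $n\geq 3$ odd, $b_n\neq0$ and $N>n/2$. By the Lefschetz hyperplane theorem, (a) also holds for smooth quadric sections of $\mathrm{Gr}(2,m)$ with $m\geq 5$ odd, where $n=2m-5$ and $N=m-2$.
\end{Example}

Assertions (ii) and (iii) have no counterpart in \cite{Sh:HZ,CGG:HZ}. For pseudo-rotations of $\CP^n$, recurrence in the spectral norm was proved in \cite{GG:PR}. On the other hand, we do not settle the conjecture in general. In contrast with \cite{Sh:HZ}, we allow no degeneracy, and the method stops at $N>n/2$; see Section \ref{sec:remarks}.

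Several ingredients of the proof are known. The growth of the shortest bar is the idea of \cite{CGG:HZ}, and the zero-energy product comes from \cite{CGG:CMD}. Steenrod operations were first applied to pseudo-rotations in \cite{Sh:St,CGG:St}; see also \cite{BSWX}. Their covariant constancy, and the observation that it determines them in low degrees, are due to Seidel and Wilkins, \cite{SW}. The new points are the algebra of Section \ref{sec:main}, the factorization in Proposition \ref{prop:socle}, and the estimate obtained by combining the two.

\section{Preliminaries}

\subsection{Conventions and notation}
We scale $\omega$ so that $[\omega]=c_1$, and otherwise follow the sign conventions of \cite{CGG:HZ}. Fix a one-periodic Hamiltonian $H$ generating $\varphi$. A capped orbit $\bx$ has action $\CA(\bx)$ and degree $|\bx|=\mu(\bx)+n$. The Floer differential increases the action and has degree one. The Novikov variable $q$ increases the action by $N$ and the degree by $2N$.

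For $k\neq 0$, let $C_k$ be the Floer cochain complex of $\varphi^k$ over a field $\F$. Let $C_0$ be the Morse complex of a function with one local minimum. We usually set $q=1$. Then $C_k$ is $\Z_{2N}$-graded and has a basis of uncapped orbits. Nothing is lost, for the cappings in a matrix coefficient are recovered from the degrees. The product is denoted by $*$, the class of a point by $\pt$, and the coefficient of $\pt$ in $b\in\HQ(M;\F)$ by $\int b$.

Define the \emph{level} (the augmented action of \cite{GG:gaps}) and the \emph{age} of an orbit by
\[
\lev(x)=\CA(\bx)-\hat\mu(\bx)/2,\qquad \age(x)=\big(|\bx|-\hat\mu(\bx)\big)/2.
\]
Neither depends on the capping, and $\lev(x^k)=k\lev(x)$. Suppose that $x$ is strongly non-degenerate and has $2m$ unit eigenvalues. By the index iteration formula (see, e.g., \cite[Sect.~2.1]{CGG:Reeb}), there are irrational numbers $\vartheta_1,\ldots,\vartheta_m$ such that
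\begin{equation}\label{eq:age}
\age(x^k)=\frac{n-m}{2}+\sum_{i=1}^m\{k\vartheta_i\},\qquad k\neq0,
\end{equation}
where $\{\cdot\}$ is the fractional part. Hence $0<\age(x^k)<n$ and $\age(x^k)+\age(x^{-k})=n$. A generator of $C_0$ is given level zero and age equal to half its Morse index. The level of a cochain is the \emph{smallest} level of an orbit occurring in it, and its age is the \emph{largest} age.

As in \cite{CGG:HZ}, an \emph{arrow} is a pair of capped orbits joined by a non-zero coefficient of the differential, and its \emph{length} is the action difference. The length $\beta_{\min}(\varphi)$ of a shortest arrow is the length of a shortest finite bar; see \cite[Sect.~4]{CGG:HZ}. We set $\beta_{\min}=\infty$ if the differential vanishes.

\subsection{Floer operations and their equivariant versions}\label{sec:operations}

\subsubsection{Products}
Let $S$ be a Riemann surface of genus zero with cylindrical ends labelled by integers. Let $\tau\colon S\to\R/\Z$ be equal to $(s,t)\mapsto kt$ on each end labelled $k$. Counting solutions $U\colon S\to M$ of
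\[
(dU-X_{H_\tau}\otimes d\tau)^{0,1}=0
\]
gives an operation between the complexes $C_k$; an end labelled $0$ is filled in and joined to a gradient half-line. Up to chain homotopy, the operation is unchanged by deformations of $(S,\tau)$, and gluing corresponds to composition; see \cite[Chap.~12]{MS}. In particular, we have products $C_k\otimes C_l\to C_{k+l}$ for all $k,l\in\Z$.

The connection $X_{H_\tau}\otimes d\tau$ is flat. Thus a solution with inputs $\bx_i$ and output $\by$ has energy $\CA(\by)-\sum\CA(\bx_i)$, and this number equals
\begin{equation}\label{eq:energy}
\lev(y)-\sum\lev(x_i)+\sum\age(x_i)-\age(y)+\frac12\Big(|\by|-\sum|\bx_i|\Big)\geq0.
\end{equation}
For fixed labels the left-hand side ranges in a discrete set. Hence the inequality is not affected by the small perturbations needed for transversality.

\subsubsection{Cyclic coverings}
Let $p$ be an odd prime, $G=\Z_p$ and $\operatorname{char}\F=p$. Then $\Ho^*(BG)=\F[u,\theta]/(\theta^2)$, where $|u|=2$ and $|\theta|=1$. Given a $G$-covering of $S$, we pull $\tau$ back to it. Over an end with label $k$ and monodromy $a\in G$ there are two possibilities.
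\begin{itemize}
\item If $a=0$, there are $p$ ends labelled $k$. They carry the group cochain complex $C(G;C_k^{\otimes p})$.
\item If $a\neq0$, there is one end labelled $pk$. It carries the equivariant Floer complex $C^{\eq}_{pk}=C_{pk}\otimes\Ho^*(BG)$, whose differential is the Floer differential plus terms of higher order in $u$ and $\theta$. For $k=0$ there are no higher order terms.
\end{itemize}
Choose the auxiliary data on the covering to depend equivariantly on a point of $EG$, and count solutions in families over $BG$. This gives an $\Ho^*(BG)$-multilinear operation on cohomology, invariant under deformations and compatible with gluing.

This is the Borel construction of \cite{Se,ShZ,Sh:HZ,SW}. It is written there for particular coverings, but does not depend on their topology. Namely, $G$ acts freely on $EG$, so the data at a given parameter value need not be symmetric and can be chosen generically. Monotonicity bounds the energy and excludes bubbling from moduli spaces of dimension at most one. It also makes all operations polynomial in $u$. (Since coverings of positive genus occur in (O3) below, we need $[\omega]=c_1$ on all of $\Ho_2(M)$.) We use the following instances.

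\smallskip\noindent(O1) A pair of pants with input labels $k,l$ and input monodromies $0,1$ is covered by a punctured sphere. It gives a chain map
\[
C(G;C_k^{\otimes p})\otimes C^{\eq}_{pl}\to C^{\eq}_{p(k+l)}.
\]
We denote by $\Sigma_b$ the result of inserting $b^{\otimes p}$ as the first argument. For $k=l=0$ this is the quantum Steenrod operation of \cite{SW}.

\smallskip\noindent(O2) Taking $l=0$ and inserting the unit as the second argument, we obtain the equivariant pair-of-pants product $\wp\colon C(G;C_k^{\otimes p})\to C^{\eq}_{pk}$. Seidel's non-vanishing theorem, \cite{Se}, proved for odd $p$ in \cite{ShZ}, states the following for $k\neq 0$. The lowest action terms of $\wp(\bx^{\otimes p})$ and $\wp(\bx^{\otimes p}\theta)$ are non-zero multiples of $u^j\bx^p$ and $u^j\bx^p\theta$, for some $j\geq0$.

\smallskip\noindent(O3) When all labels are zero, we allow pairs of pants with arbitrary input monodromies $a,a'$. They define an associative $G$-graded product on the direct sum of $\Ho^*(G;\HQ(M;\F)^{\otimes p})$ and one copy of $\Ho^*(M)\otimes\Ho^*(BG)$ for each $a\neq0$. Associativity comes from the two decompositions of a covering of the four-punctured sphere. For even $b$, the element $b^{\otimes p}$ is central, since left and right multiplication by it are defined by the same covering. Algebras of this kind are familiar from orbifold theory; cf.\ \cite{JKK}.

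\section{The algebra of a level}

\subsection{Main result}\label{sec:main}
In this section $\varphi$ is strongly non-degenerate and perfect, with $r$ fixed points, and $\F$ is the algebraic closure of $\F_p$, where $p$ is odd. The first part of the following lemma is a weak form of the growth of the shortest bar from \cite{CGG:HZ,Sh:HZ}.

\begin{Lemma}\label{lem:long}
{\rm(i)} For $k\neq0$, all arrows of $C^{\eq}_{pk}$, and hence all arrows of $C_{pk}$, have length at least $2\beta_{\min}(\varphi^k)$.

{\rm(ii)} For large $|k|$, all arrows of $C_k$ and of $C^{\eq}_{pk}$ strictly increase the level.
\end{Lemma}

\begin{proof}
(i) Here we keep the variable $q$. Let $g$ generate $G$, and set $\mathcal N=\sum g^i=(1-g)^{p-1}$. The differential of $C(G;C_k^{\otimes p})$ sends $z$ to $dz\pm(1-g)z\theta$, and $z\theta$ to $(dz)\theta\pm u\mathcal Nz$. For a generator $\bx$ of $C_k$, put $z=\bx^{\otimes p}$ and $y=d\bx\otimes\bx^{\otimes(p-1)}$. Then $dz=\mathcal Ny$ and $\mathcal Nz=0$. With suitable signs, the cochains
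\[
Z=uz\pm y\theta,\qquad Z'=z\theta\pm(1-g)^{p-2}y
\]
have differentials $\pm(dy)\theta$ and $\pm(1-g)^{p-2}dy$. Every word in $dy$ has two factors $d\bx$. Thus these differentials have action at least $p\CA(\bx)+2\beta_{\min}(\varphi^k)$.

By (O2), $\wp(Z)$ and $\wp(Z')$ begin with non-zero $\F[u]$-multiples of $\bx^p$ and $\bx^p\theta$. Since $\varphi$ is perfect, every generator of $C^{\eq}_{pk}$ is, over $\F(u)$, a convergent combination of cochains $q^i\wp(Z)$ and $q^i\wp(Z')$ of no smaller action. As $\wp$ is a filtered chain map, (i) follows.

(ii) The number of finite bars of $\varphi^k$ is $(r-\dim\Ho^*(M;\F))/2$ for all $k\neq0$. If it is zero, there are no arrows, by (i). Otherwise, by the stability of barcodes, \cite{UZ}, the differences $\beta_{\min}(\varphi^{k+1})-\beta_{\min}(\varphi^k)$ are bounded.

By \eqref{eq:energy}, the length of an arrow of $C_k$ is within $n+1$ of the difference of levels. Hence there is $\delta>0$ such that, for each $k>0$, either $\beta_{\min}(\varphi^k)\leq n+1$ or $\beta_{\min}(\varphi^k)\geq\delta k-n-1$. The same alternative must therefore hold for all large $k$. It is the second one, because $\beta_{\min}(\varphi^{p^j})\to\infty$ by (i). The same argument applies to $\varphi^{-1}$. Using (i) again, we see that for large $|k|$ all arrows in question are longer than $n+1$. By \eqref{eq:energy}, they strictly increase the level.
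\end{proof}

From now on we require that
\begin{equation}\label{eq:p}
p>\max\{6n+4,\,2r,\,N\}.
\end{equation}
We say that $\varphi$ is \emph{prepared} if $\varphi=\psi^{2p}$, where $\psi$ is perfect, the conclusion of Lemma \ref{lem:long}(ii) holds for $\psi$ for all $k\neq0$, and distinct levels of fixed points of $\psi$ differ by more than $(2p+1)n+1$. Some iterate of $\varphi$ is prepared, and then so are all its positive iterates.

Assume that $\varphi$ is prepared. Select a level and make it zero by adding a constant to $H$. The cochains of level $\geq0$ and those of level $>0$ form subcomplexes. Denote by $V_k$ the cohomology of their quotient in $C_k$, and by $E_k$ the cohomology of their quotient in $C^{\eq}_{pk}$. For $k\neq0$ these quotients have zero differential. Thus $V_k$ has the basis $x^k$, and $E_k$ has the $\F[u]$-basis $x^{pk}$, $x^{pk}\theta$, where $x$ runs through the fixed points of level zero. Furthermore, $V_0=\HQ(M;\F)$ and $E_0=V_0\otimes\Ho^*(BG)$. Set
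\[
R=\bigoplus_{k\in\Z}V_k.
\]

\begin{Lemma}\label{lem:R}
\begin{itemize}
\item[(i)] $R$ is a unital, associative, graded commutative algebra. For $k\neq 0$, the bases $\{x^k\}$ and $\{x^{-k}\}$ are dual, up to signs, for the pairing $\int b*b'$.
\item[(ii)] Every $b\in V_k$ gives $\Ho^*(BG)$-linear maps $\Sigma_b\colon E_l\to E_{k+l}$, of degree $p|b|$ if $b$ is homogeneous. They are additive in $b$, $\Sigma_{cb}=c^p\Sigma_b$ for $c\in\F$, and $\Sigma_b\Sigma_{b'}=\Sigma_{b*b'}$ for even $b$.
\item[(iii)] Set $P(b)=\Sigma_b(1)$. As $b$ runs through a basis of $V_k$, the elements $P(b)$ and $\theta P(b)$ form a basis of $E_k\otimes_{\F[u]}\F(u)$.
\item[(iv)] For $k\neq0$ and $b\in V_k$, the matrix entries of $\theta\Sigma_b$ are polynomials in $u$ of degree at most $p\age(b)+n+1$.
\end{itemize}
\end{Lemma}

\begin{proof}
The operations and homotopies involved are built from counts on connected surfaces with at most $2p+1$ inputs and $|\by|-\sum|\bx_i|\leq1$. By \eqref{eq:energy}, the level of the output is at least the sum of the levels of the inputs minus $(2p+1)n+1$. The gaps between levels are larger than this constant. So inputs of level $\geq0$ give an output of level $\geq0$, and of level $>0$ if one of the inputs has positive level. Hence all these maps descend to the quotients.

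Next we check that the induced maps do not depend on $\tau$. Up to homotopy, two choices of $\tau$ differ by integer shifts along the ends. It therefore suffices to show that the shift by one period of $\varphi$ acts trivially on $V_k$ and $E_k$ for $k\neq0$. This shift is $T^{2p}$, where $T$ is the shift by one period of $\psi$. The zero-energy part of $T$ is diagonal with entries $\pm1$, and by \eqref{eq:energy} the rest strictly decreases the age. So $T^2-1$ is a nilpotent matrix of size at most $2r<p$, and $T^{2p}-1=(T^2-1)^p=0$.

The identities in (i) and the composition law in (ii) now follow by deformation and gluing. The assertion about the pairing is Poincar\'e duality. The cochain $(b+b')^{\otimes p}-b^{\otimes p}-b'^{\otimes p}$ lies in the image of $\mathcal N$, so its class is killed by $u$. As $E_{k+l}$ is free over $\F[u]$, this gives additivity.

For $k\neq0$, (iii) follows from (O2). For $k=0$, it follows in the same way from the fact that the zero-energy part of $P(b)$ is the total Steenrod power; see (Q2) in Section \ref{sec:socle}. Finally, for a solution contributing to the coefficient of $u^j$ in $\theta\Sigma_b$, all levels vanish and $|\by|-\sum|\bx_i|\leq2-2j$. Thus (iv) follows from \eqref{eq:energy}.
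\end{proof}

By a \emph{character} we mean a unital $\F$-algebra homomorphism to $\F$. It need not respect any grading, but it vanishes on odd elements because they square to zero. The following estimate is the key to the paper.

\begin{Theorem}\label{thm:main}
Assume that $N>n/2$. Let $\chi$ be a character of $R$ with $\chi(c_1)=0$. Let $k\neq0$, and suppose that $\chi$ is non-zero on some element of $V_k$ of degree $0\in\Z_{2N}$. Then there is an orbit $x^k\in V_k$ of degree $0$ such that
\[
\chi(x^k)\neq0\quad\text{and}\quad\age(x^k)<n/2+1/4.
\]
\end{Theorem}

The proof is given in Section \ref{sec:proof}, after some preparation in Section \ref{sec:socle}.

\subsection{Implications and the proof of Theorem \ref{thm:HZ}}\label{sec:implications}
Let $r$ be the number of periodic points of $\varphi$. Fix a prime $p$ satisfying \eqref{eq:p} and such that $\Ho^*(M;\Z)$ has no $p$-torsion. Then $c_1$ is not invertible in $\HQ(M;\F)$. Passing to an iterate, we may assume that $\varphi$ is perfect and prepared. The proof has five steps.

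\medskip\noindent\emph{Step 1: The choice of a level and a character.}
The generalized kernel of multiplication by $c_1$ is a non-zero graded direct factor of $\HQ(M;\F)$. Let $e$ be its unit, and let $e_k\in\HF(\varphi^k)$ be the corresponding class. For $k\geq1$, let $a(k)$ be the largest $a$ such that $e_k$ has a representative of level $\geq ka$. This is the level of a fixed point, so $a(k)$ attains its maximum. Replacing $\varphi$ by an iterate and shifting $H$, we may assume that $a(1)=0\geq a(j)$ for all $j\geq1$. We form $R$ at this level.

Let $z$ be a cocycle of degree $0$ and level zero representing $e_1$, and let $v\in V_1$ be the image of $e*z$. The cocycle $(e*z)^{j}$ represents $e_j$, so it cannot have positive level. Thus $v^j\neq0$ for all $j$. It follows that $1-v$ is not invertible in the $\Z$-graded algebra $R$, i.e., $R/(1-v)\neq0$. The images of the spaces $V_k$ in this quotient increase with $k$ and exhaust it, so its dimension is at most $r$. Hence it has a character. We obtain a character $\chi$ of $R$ with $\chi(v)=1$. Since $e*v=v$, we have $\chi(e)=1$, and therefore $\chi(c_1)=0$.

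\medskip\noindent\emph{Step 2: An orbit of small age.}
Fix a small $\epsilon\in(0,1/4)$. There are arbitrarily large $k$ such that $k\hat\mu(x)/2$ is within $\epsilon$ of $N\Z$ for all fixed points $x$. For such $k$, the age of every orbit of $\varphi^{\pm k}$ of degree $0$ is within $\epsilon$ of $N\Z$. We have $\chi(v^k)=1$ and $n/2+1/4\leq N-1/4$. Hence Theorem \ref{thm:main} gives a fixed point $x$ with
\[
\chi(x^k)\neq0\quad\text{and}\quad\age(x^k)<\epsilon.
\]
We take $x^k$ to be of least age among the orbits in $V_k$ not killed by $\chi$. By \eqref{eq:age}, $x$ is elliptic and $\{k\vartheta_i\}<\epsilon$ for $i=1,\ldots,n$. Since $\epsilon$ is arbitrary and there are finitely many fixed points, this proves (ii) for our iterate.

\medskip\noindent\emph{Step 3: The orbit $x^k$ is invertible in $R$.}
Let $\Gamma\subset\R^n/\Z^n$ be the closed subgroup generated by $\vartheta=(\vartheta_i)$. If $\epsilon$ is small enough, $\Gamma$ meets the cube $(-\epsilon,\epsilon)^n$ in a piece of a linear subspace. It then contains one half of the vector $(\{k\vartheta_i\})$. The points $-l\vartheta$ with $l\geq k$ are dense in $\Gamma$. So there is $l\geq k$ with $\{-l\vartheta_i\}<\{k\vartheta_i\}$ for all $i$, and
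\[
\age(x^{k+l})+\age(x^{-l})=\age(x^k).
\]

Consider the product $x^{k+l}*x^{-l}\in V_k$. The only solution of zero energy with these inputs is $U=x\circ\tau$, and it has index zero by the last identity. It is regular, as in \cite{CGG:CMD}. Indeed, the linearized connection is flat, so an element of the kernel of the linearization has zero energy. It is then parallel, and it vanishes because it decays at the ends. By \eqref{eq:energy}, the solutions of positive energy have outputs of age less than $\age(x^k)$, and these are killed by $\chi$. Hence
\[
\chi(x^{k+l})\,\chi(x^{-l})=\pm\chi(x^k)\neq0.
\]
Thus $\chi$ is non-zero on $(x^{-l})^{2N}*v^{2Nl-k}$, which is an element of $V_{-k}$ of degree $0$. Applying Theorem \ref{thm:main} to $-k$, we find, as in Step 2, a fixed point $y$ with $\chi(y^{-k})\neq0$ and $\age(y^{-k})<\epsilon$.

Put $X=x^k$ and $Y=y^{-k}$. The class $X*Y\in V_0$ is non-zero, since $\chi$ does not kill it. By \eqref{eq:energy}, it is made of critical points of index less than $4\epsilon<1$. Therefore
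\begin{equation}\label{eq:inverse}
X*Y=Y*X=c\cdot1,\qquad c\neq0.
\end{equation}

\medskip\noindent\emph{Step 4: All fixed points have level zero.}
Suppose that a fixed point $w$ has level $b>0$. Take $j$ large and set $W=w^j\in C_j$. A product or a homotopy with at most three inputs lowers the sum of the levels by at most $3n+1$, which is less than any gap between levels. The differential strictly increases the level. Hence the associativity homotopy and \eqref{eq:inverse} give
\[
Y*(X*W)=cW+(\text{terms of level}>jb).
\]
On the other hand, $X*W\in C_{j+k}$ has level at least $jb-3n-1$. For large $j$ this exceeds $(j+k)b'$ for every level $b'<b$. So $X*W$ has level at least $(j+k)b$. Then $Y*(X*W)$ has level at least $jb+kb-3n-1>jb$, a contradiction. If $b<0$, the same argument applies with $X$ and $Y$ interchanged.

\medskip\noindent\emph{Step 5: Conclusion.}
By Step 4 and \eqref{eq:energy}, all arrows of all iterates have length at most $n+1$, over any field. In characteristic $p'>0$ we have $\beta_{\min}(\varphi^{p'k})\geq2\beta_{\min}(\varphi^k)$. This is Lemma \ref{lem:long}(i) for odd $p'$, and it is proved in \cite[Sect.~3.2]{CGG:HZ} for $p'=2$. So there are no arrows, and $r=\dim\Ho^*(M;\F_{p'})$ for every prime $p'$. By universal coefficients, $\Ho^*(M;\Z)$ is torsion-free of rank $r$. The original map has at least $r$ fixed points by Floer's theorem, so all its periodic points are fixed. This proves (i) and (ii).

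Now $V_k=\HF(\varphi^k)$ for all $k$. By \eqref{eq:inverse}, $X$ and $Y$ correspond to invertible elements of the finite ring $\HQ(M;\F_p)|_{q=1}$. Let $J$ be the order of its group of units. Then $X^J$ and $Y^J$ represent the unit in $\HF(\varphi^{\pm Jk})$, and they have age less than $J\epsilon$ by \eqref{eq:energy}. An orbit of level zero, capped so as to have degree zero, has action equal to minus its age. Thus the spectral invariants of the unit for $\varphi^{\pm Jk}$ exceed $-J\epsilon$, and $\gamma(\varphi^{Jk})<2J\epsilon$. As $J$ is independent of $\epsilon$, this proves (iii). \qed

\begin{proof}[Proof of Corollary \ref{cor:Conley}]
Suppose that $\varphi$ has finitely many periodic points. We saw in Step 5 that $\Ho^*(M;\Z)$ is torsion-free. Let $M'\to M$ be a finite connected covering. Spheres lift, so $M'$ has the same $N$, and the pull-back is an injective homomorphism of rational quantum cohomology rings. Thus $c_1$ is a zero divisor for $M'$ too, and the proof above applies to the Hamiltonian lift of $\varphi$. Let $x'$ be a point in the same fiber as the point $x$ from Step 2. Then $(x')^k$ has the same level and age as $X$, so $(x')^k*Y$ is a multiple of the unit. By \eqref{eq:inverse}, $(x')^k$ is proportional to $X$. Hence $x'=x$, and the covering is trivial.
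\end{proof}

\section{The Steenrod operation of a socle class}\label{sec:socle}

This section involves no dynamics. Let $A=\HQ(M;\F)$ with $q=1$, where $\F=\overline{\F}_p$ and $p>\max\{n+1,N\}$. For $b\in A$, denote by $Q_b$ the endomorphism of $A[u]$ obtained from the quantum Steenrod operation $\Sigma_b$ by setting $\theta=0$. For $y\in\Ho^i(M)$, give $u^jy$ the \emph{weight} $j+i/2$. The weight of a sum is the largest weight of its terms. We use the following properties from \cite{SW}.

\begin{itemize}
\item[(Q1)] $Q_1$ is the identity. For even $b$, we have $Q_bQ_{b'}=Q_{b*b'}$, and $Q_b|_{u=0}$ is quantum multiplication by the $p$th power of $b$.
\item[(Q2)] For $b\in\Ho^i(M)$, spheres of Chern number $Nd$ contribute to $Q_b$ an operator raising the weight by $pi/2-Nd$. For $d=0$, this is the cup product with the total Steenrod power of $b$. The latter is a non-zero multiple of $u^{(p-1)i/2}b$ plus terms in $\Ho^{>i}(M)[u]$.
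\item[(Q3)] For even $b$, $Q_b$ commutes with the operator
\[
\nabla=\wt-\,u^{-1}c_1*
\]
on $A[u^{\pm1}]$, where $\wt$ multiplies each term by its weight.
\end{itemize}
The last property is a restatement of the main theorem of \cite{SW}. By that theorem, before we set $q=1$, the operation commutes with $Nq\partial_q+u^{-1}c_1*$. For homogeneous $b$ its degree is divisible by $p$, so it also commutes with $Nq\partial_q+\wt$. The difference of these two operators is $\nabla$.

Let $\chi$ be a character of $A$ with $\chi(c_1)=0$. Define the even class $\sigma\in A$ by $\int b*\sigma=\chi(b)$ for all $b$. Then
\[
b*\sigma=\chi(b)\sigma\quad\text{and}\quad\sigma=\pt+(\text{classes of lower degree}).
\]
Equip $A[u]$ with the pairing $(x,y)=\int x(-u)\cup y(u)$. A vector in a free $\F[u]$-module is \emph{primitive} if its coordinates have no common factor. For a vector $s$ and a functional $\ell$, we write $s\otimes\ell$ for the operator $y\mapsto\ell(y)s$.

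\begin{Proposition}\label{prop:socle}
{\rm(i)} There are a primitive even $s\in A[u]$ and integers $m,\alpha\geq0$ such that
\[
Q_\sigma=u^m\,s\otimes\ell,\qquad \ell=(s,\cdot),\qquad m+2\alpha=n(p-1),
\]
and the top weight part of $s$ is a non-zero multiple of $u^\alpha\pt$.

{\rm(ii)} Assume that $N>n/2$. Let $s_i$ be the non-zero $\Z_{2N}$-homogeneous components of $s$, with $s_0$ containing $u^\alpha\pt$, and set $\ell_i=(s_i,\cdot)$. Then, for any polynomials $g_i\in\F[u]$ with $g_0\neq0$, both $\sum g_is_i$ and $\sum g_i\ell_i$ have degree in $u$ at least $\deg g_0+\alpha$.
\end{Proposition}

\begin{proof}
\emph{Step 1: Factorization.}
By (Q2), the vectors $Q_b(1)$ span $A\otimes\F(u)$. By (Q1), $Q_\sigma Q_b(1)=\chi(b)^pQ_\sigma(1)$. The top weight part of $Q_\sigma$ is a non-zero multiple of the cup product with $u^{n(p-1)}\pt$. Thus $Q_\sigma$ has rank one, and $Q_\sigma=\kappa\,s\otimes\ell$ with $s$ and $\ell$ primitive and $\kappa\in\F[u]$.

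Fix $u_0\in\F\setminus\{0\}$ and reduce the algebra from (O3) modulo $(\theta,u-u_0)$. We obtain an associative algebra $\bigoplus_{a\in G}A_a$ with the following properties.
\begin{itemize}
\item $A_0$ consists of the elements $b^{\otimes p}$, $b\in A$, since the free summands of $A^{\otimes p}$ contribute only $u$-torsion to group cohomology. It carries the trace $\tr(b^{\otimes p})=(\int b)^p$.
\item For $a\neq0$, $A_a=\Ho^*(M)$. The central element $\hat\sigma=\sigma^{\otimes p}$ acts on $A_a$ as $Q_\sigma|_{u=u_0/a}$, since the covering with monodromies $0,a$ differs from that in (O1) by an automorphism of $G$.
\item For $a\neq0$, the pairing $\tr(xy)$ between $A_a$ and $A_{-a}$ is the Poincar\'e pairing. Indeed, it counts spheres with constraints only at the two fixed points, and this is the count defining $Q_1$.
\end{itemize}
The identity $\tr((\hat\sigma x)y)=\tr(x(\hat\sigma y))$ on $A_{-1}\times A_1$, for all $u_0$, says that $Q_\sigma$ is self-adjoint for $(\cdot\,,\cdot)$. Hence we can take $\ell=(s,\cdot)$. Comparing the top weight parts, we see that $s$ begins with a multiple of $u^\alpha\pt$, where
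\begin{equation}\label{eq:kappa}
\deg\kappa+2\alpha=n(p-1).
\end{equation}

\smallskip\noindent\emph{Step 2: Consequences of covariant constancy.}
By (Q3), the line spanned by $s$ is $\nabla$-invariant: $\nabla s=\rho s$ with $\rho\in\F(u)$. Since $s$ is primitive, $u\rho$ is a polynomial. Since $\nabla$ does not raise the weight, $\rho=\nu-\lambda/u$ with $\nu,\lambda\in\F$. Here $c_1*s(0)=\lambda s(0)$ and $s(0)\neq0$. By (Q1),
\begin{equation}\label{eq:eigen}
Q_bs=\chi(b)^ps\quad\text{for even } b.
\end{equation}
Taking $b=c_1$ and $u=0$, we get $\lambda^p=0$. Thus $\nabla s=\nu s$.

A direct calculation gives $(\nabla x,y)+(x,\nabla y)=(u\partial_u+n)(x,y)$. Hence $\ell(\nabla y)=(u\partial_u+n-\nu)\ell(y)$, and (Q3) becomes $u\kappa'=(n-2\nu)\kappa$. So all exponents in $\kappa$ are congruent modulo $p$, i.e., $\kappa=u^m\kappa_1(u^p)$ with $\kappa_1(0)\neq0$. By \eqref{eq:kappa}, $\kappa$ has at most $n$ distinct non-zero roots.

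\smallskip\noindent\emph{Step 3: The polynomial $\kappa$ is a monomial.}
Suppose that $\kappa(u_0)=0$ with $u_0\neq0$, and consider the algebra from Step 1. The functional $\hat\chi(z)=\tr(\hat\sigma z)$ on $A_0$ sends $b^{\otimes p}$ to $\chi(b)^p$, so it is multiplicative. Let
\[
G'=\{a\in G\mid\hat\sigma A_a\neq0\}.
\]
By the non-degeneracy of the pairing, $a\in G'$ if and only if $\hat\chi(xy)\neq0$ for some $x\in A_a$ and $y\in A_{-a}$ of the same parity. Take such pairs $x,y$ and $x',y'$ for $a$ and $a'$. The element $x'y'\in A_0$ is even, hence central, and
\[
\hat\chi\big((xx')(y'y)\big)=\hat\chi(x'y')\,\hat\chi(xy)\neq0.
\]
Thus $G'$ is a subgroup of $G$. For $a\neq0$, we have $a\in G'$ if and only if $\kappa(u_0/a)\neq0$. Since $1\notin G'$, the subgroup is trivial. Then $\kappa$ has $p-1>n$ distinct non-zero roots, contrary to Step 2. So $\kappa_1$ is constant, and after rescaling $s$ we obtain (i).

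\smallskip\noindent\emph{Step 4: Proof of {\rm(ii)}.}
We first show that the $s_i$ are independent over $\F(u)$. For an $N$th root of unity $\zeta\in\F$, let $r_\zeta$ multiply even elements of degree $2j$ by $\zeta^j$. The vectors $r_\zeta s$ have the same $\F$-span as the $s_i$. We have $r_\zeta Q_br_\zeta^{-1}=Q_{r_\zeta b}$. So $r_\zeta s$ is a primitive vector spanning the image of $Q_{r_\zeta\sigma}$ over $\F(u)$, and it satisfies \eqref{eq:eigen} for the character $\chi\circ r_\zeta^{-1}$. If two of these characters agree, the corresponding classes $r_\zeta\sigma$ are proportional, and hence the vectors $r_\zeta s$ are proportional over $\F$. Vectors with distinct characters are independent over $\F(u)$. Thus the span has the same dimension over $\F$ and over $\F(u)$, which proves the claim.

Next we show that the top weight parts of the $s_i$ are also independent over $\F(u)$. Write $\nabla=\wt-\sum_{d\geq0}D_d$, where $D_d$ lowers the weight by $Nd$. The operator $D_0=u^{-1}c_1\cup$ is nilpotent. Since $\nabla$ preserves the $\Z_{2N}$-grading, $\nabla s_i=\nu s_i$. The top weight part of this equation shows that the weight $\nu_i$ of $s_i$ equals $\nu$ in $\F$. Hence $t_i=u^{-\nu_i}s_i$ satisfies $\nabla t_i=0$. Moreover,
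\[
\nu_i\leq\alpha+n\leq n(p+1)/2<Np,
\]
because $2N\geq n+1$ and $p>n$. So every $\F$-linear combination $t$ of the $t_i$ has the form $\sum_{0\leq d<p}t^{(d)}$, with $t^{(d)}$ of pure weight $-Nd$. The equation $\nabla t=0$ reads
\[
(Nd+D_0)\,t^{(d)}=-\sum_{j\geq1}D_j\,t^{(d-j)}.
\]
For $0<d<p$ the operator on the left is invertible. Thus $t^{(0)}=0$ implies $t=0$, and the vectors $t_i^{(0)}$ are independent over $\F$. As they all have pure weight zero, they are independent over $\F(u)$.

It follows that the top weight terms in $\sum g_is_i$ cannot cancel. This vector therefore has weight at least $\deg g_0+\alpha+n$, and so its degree in $u$ is at least $\deg g_0+\alpha$. The assertion for the $\ell_i$ follows by Poincar\'e duality.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and further remarks}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
The idea is that the operation $\Sigma$ of the class dual to $\chi$ must contain at least half of the factorization $u^ms\otimes\ell$. By Lemma \ref{lem:R}(iv), this forces the class to have large age.

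Using the pairing from Lemma \ref{lem:R}(i), let $\sigma\in V_0$, $\xi\in V_{-k}$ and $\eta\in V_{-2k}$ be the even elements dual to the restrictions of $\chi$ to $V_0$, $V_k$ and $V_{2k}$. Since $\chi$ is multiplicative,
\begin{equation}\label{eq:dual}
\begin{aligned}
\sigma*b&=\chi(b)\sigma, & \xi*b&=\chi(b)\xi &&\text{for } b\in V_0,\\
\xi*b&=\chi(b)\sigma, & \eta*b&=\chi(b)\xi &&\text{for } b\in V_k.
\end{aligned}
\end{equation}
Let $s$, $\ell$, $m$ and $\alpha$ be given by Proposition \ref{prop:socle}, and extend $\ell$ to $E_0$ by zero on $\theta E_0$. The proof has three steps.

\medskip\noindent\emph{Step 1: Divisibility.}
For $j=0$ and $j=k$, define an $\F(u)$-linear functional $L_j$ on $E_j\otimes\F(u)$ by
\[
L_j(P(b))=\chi(b)^p,\qquad L_j(\theta P(b))=0.
\]
This is possible by Lemma \ref{lem:R}(iii). From Lemma \ref{lem:R}(ii), \eqref{eq:dual} and $\theta^2=0$, we obtain
\begin{align*}
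\theta\Sigma_\sigma|_{E_0}&=\theta P(\sigma)\otimes L_0, &
\theta\Sigma_\xi|_{E_0}&=\theta P(\xi)\otimes L_0,\\
\theta\Sigma_\xi|_{E_k}&=\theta P(\sigma)\otimes L_k, &
\theta\Sigma_\eta|_{E_k}&=\theta P(\xi)\otimes L_k.
\end{align*}
The first operator equals $u^m\theta s\otimes\ell$. So $\theta P(\sigma)=f\,\theta s$ and $L_0=u^m\ell/f$ for some non-zero $f\in\F(u)$. Set
\[
w=(u^m/f)\,\theta P(\xi),\qquad\ell'=fL_k.
\]
The other three identities become
\begin{equation}\label{eq:three}
\theta\Sigma_\xi|_{E_0}=w\otimes\ell,\qquad
\theta\Sigma_\xi|_{E_k}=\theta s\otimes\ell',\qquad
u^m\,\theta\Sigma_\eta|_{E_k}=w\otimes\ell'.
\end{equation}
The operators $\theta\Sigma_\xi$ and $\theta\Sigma_\eta$ have polynomial entries, and $s$ and $\ell$ are primitive. Hence $w$ and $\ell'$ have polynomial coordinates. Writing $\ord$ for the order of vanishing at $u=0$, we get from the third identity
\begin{equation}\label{eq:ord}
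\ord w+\ord\ell'\geq m.
\end{equation}

\medskip\noindent\emph{Step 2: The component of degree $2n$.}
Let $\xi'$ be the component of $\xi$ of degree $2n\in\Z_{2N}$. Explicitly,
\begin{equation}\label{eq:xi}
\xi'=\sum\pm\chi(x^k)\,x^{-k},
\end{equation}
where the sum is over the orbits $x^k\in V_k$ of degree $0$. Since $p$ is prime to $2N$, the operator $\theta\Sigma_{\xi'}$ is the component of $\theta\Sigma_\xi$ of degree $2pn+1$. By \eqref{eq:three},
\begin{equation}\label{eq:components}
\theta\Sigma_{\xi'}|_{E_0}=\sum_iw_i\otimes\ell_i,\qquad
\theta\Sigma_{\xi'}|_{E_k}=\sum_i\theta s_i\otimes\ell'_i.
\end{equation}
Here $w_i$ is the component of $w$ of degree $2pn+1-|\ell_i|$, and $\ell'_i$ is the component of $\ell'$ of degree $2pn-|s_i|$.

We claim that $w_0\neq0$ and $\ell'_0\neq0$. By hypothesis, there is $v\in V_k$ of degree $0$ with $\chi(v)=1$. The map $\Sigma_v$ preserves degrees, and
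\[
\Sigma_vw=(u^m/f)\,\theta P(\sigma)=u^m\theta s,\qquad
\ell'\circ\Sigma_v|_{E_0}=fL_0=u^m\ell.
\]
We have $|s_0|=2\alpha+2n$, $|\ell_0|=2\alpha$ and $pn=m+2\alpha+n$. Comparing degrees, we find that $\Sigma_vw_0=u^m\theta s_0$ and $\ell'_0\circ\Sigma_v=u^m\ell_0$. This proves the claim.

\medskip\noindent\emph{Step 3: The estimate.}
Pick a coordinate of $E_{-k}$ in which $w_0$ is non-zero. The corresponding row of the first matrix in \eqref{eq:components} is $\sum g_i\ell_i$, where $g_0$ is a non-zero polynomial divisible by $u^{\ord w}$. By Proposition \ref{prop:socle}(ii), this row has degree at least $\ord w+\alpha$. In the same way, some column of the second matrix has degree at least $\ord\ell'+\alpha$. Adding these bounds and using Lemma \ref{lem:R}(iv) and \eqref{eq:ord}, we obtain
\[
2\big(p\age(\xi')+n+1\big)\geq\ord w+\ord\ell'+2\alpha\geq m+2\alpha=n(p-1).
\]
By \eqref{eq:p}, it follows that
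\[
\age(\xi')\geq\frac n2-\frac{3n+2}{2p}>\frac n2-\frac14.
\]
So some orbit $x^{-k}$ occurring in \eqref{eq:xi} has age greater than $n/2-1/4$. Then $x^k$ has degree $0$, $\chi(x^k)\neq0$, and $\age(x^k)=n-\age(x^{-k})<n/2+1/4$. \qed

\subsection{The role of the hypotheses}\label{sec:remarks}
The inequality $N>n/2$ is used twice. In Proposition \ref{prop:socle}(ii), it ensures that the flat sections $t_i$ have degree less than $p$ in the Novikov variable. In Steps 2 and 3 of Section \ref{sec:implications}, it turns the bound $n/2+1/4$ on the age into the bound $\epsilon$. The second use is the more serious one. All iterates of a hyperbolic point have age exactly $n/2$, so for $N\leq n/2$ an estimate like Theorem \ref{thm:main} cannot by itself produce an elliptic point.

The condition $\chi(c_1)=0$ is what makes each homogeneous component $s_i$ an eigenvector of $\nabla$. Without it, $\nabla$ mixes these components, and our argument does not isolate the orbits of degree $0$. Thus, for $N>n/2$ and strongly non-degenerate maps, the case left open by Theorem \ref{thm:HZ} and \cite{Sh:HZ} is that in which $c_1$ is invertible and $\HQ^{\mathrm{even}}(M;\Q)$ is not semi-simple.

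Finally, non-degeneracy is used essentially in Step 3 of Section \ref{sec:implications}. By \eqref{eq:age}, a fixed point with positive iterates of small age also has negative iterates of small age. The analogous statement fails for the local Floer cohomology of a symplectically degenerate extremum, and the degenerate case would require an additional argument.

\end{document}
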